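\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}
\title{Moderate Deviation Principles for Asymmetric Exclusion Processes of Finite Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A path space moderate deviation principle is proved for stationary finite range exclusion processes on $\Z$ with nonzero drift, at every scale between KPZ fluctuations and hydrodynamic large deviations. The rate function is cubic and does not depend on the jump kernel. The proof rests on the stochastic control representation for Poisson functionals.

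\medskip\noindent\textbf{MSC 2020 subject classifications:} 60F10, 60K35, 82C22
\end{abstract}

\section{Introduction}

Rare events for asymmetric exclusion processes have mostly been studied at two extreme scales. At the hydrodynamic scale the density follows the entropy solution of Burgers' equation \cite{Rez}. Jensen \cite{Jen} and Varadhan \cite{Var04} related large deviations from it to non-entropic shocks, and Quastel and Tsai \cite{QT} used determinantal formulas to prove a full large deviation principle (LDP) for the totally asymmetric nearest neighbor process (TASEP). At the other extreme are the Kardar--Parisi--Zhang (KPZ) fluctuations, of order $t^{1/3}$, which for stationary nearest neighbor models follow the Baik--Rains law \cite{BR,FS,Agg}. Das, Dauvergne and Vir\'ag \cite{DDV} proved an LDP for the limiting object at that scale, the directed landscape; see also \cite{DT}.

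Our aim is to describe all the scales in between. Under a Bernoulli measure, a change of density of size $a$ over $N$ sites has probability about $e^{-ca^2N}$, and the nonlinearity of the flux acts on it after a time of order $N/a$. The choice $a=1$ is the hydrodynamic scale and $a=N^{-1/2}$ is the KPZ scale. The moderate deviation problem asks for an LDP with speed of order $a^2N$ whenever
\begin{equation}\label{range}
N^{-1/2}\ll a\ll 1 .
\end{equation}
KPZ universality suggests that the answer should depend neither on $a$ nor on the jump kernel.

For symmetric exclusion, path space moderate deviations are Gaussian and go back to \cite{GQ}. Less is known in the presence of drift. Laws of large numbers in this scaling were obtained in \cite{Sep} for a stick process, and in \cite{TV} for more general systems, before shocks and in part of the range \eqref{range}. One-point moderate deviation estimates are available for exponential last passage percolation \cite{LR,EJS} and for nearest neighbor exclusion \cite{LS}. These use exact formulas or order properties that are lost once particles can jump over each other. For finite range kernels, Quastel and Valk\'o \cite{QV} obtained second moment bounds of the correct order from \cite{BS} and a resolvent comparison of Sethuraman \cite{Set}. A related comparison is used in \cite{QS} to study convergence to the KPZ fixed point. Neither second moments nor limits in law determine exponential rates throughout \eqref{range}. We know of no path space result in this range, even for TASEP.

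In this paper we prove the moderate deviation principle for the stationary height function, for every irreducible finite range kernel with nonzero drift and on the whole range \eqref{range} (Theorem \ref{main}). As an example, with unit drift, density $\rho$ and $\chi=\rho(1-\rho)$, the current $J_t$ across a characteristic satisfies
\begin{equation}\label{BRtail}
\log\PP\big(J_t\le \E J_t-s\chi^{2/3}t^{1/3}\big)=-\big(\tfrac23+o(1)\big)s^{3/2},\qquad 1\ll s\ll t^{2/3}.
\end{equation}
Thus the tail exponent of the Baik--Rains law, with its constant, is universal in this class up to the large deviation scale.

We now comment on the proof. The method is that of Budhiraja, Dupuis and Ganguly \cite{BDG}. Exponential moments are represented through controlled Poisson noise \cite{BDM}, the control is split into a part bounded in $L^2$ and a part bounded in $L^1$, and limits of controlled processes are identified. We apply the splitting while running the \emph{value function of TASEP} along the \emph{optimally controlled finite range process}. This transfers exponential moment bounds from one model to the other (Theorem \ref{comp}). It is a nonlinear version of the comparison in \cite{Set}, and it uses the cancellation behind the sector condition of \cite{Var95}.

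The transfer loses a constant, and the rest of the proof recovers it. Heights are not ordered by the dynamics, but they obey an approximate maximum principle, which is a local form of the macroscopic stability of \cite{BM,BGRS}. Touching arguments, as for monotone schemes \cite{BaSo}, then show that limits solve a control problem whose cost carries an unknown constant $c_*$. A path that is extremal for $c_*$ must contain a straight non-entropic shock, and stationarity then gives $c_*=2/3$. The lower bound builds such shocks by time reversal, an idea present in \cite{Jen,Var04,QT}.

Section \ref{s2} introduces the model and states the results. Sections \ref{s3} and \ref{s4} contain the proofs, and Section \ref{s5} derives \eqref{BRtail}.

\medskip\noindent\textbf{Notation:} Positive constants $c,C$ may change from line to line. Relative entropy is written $\Ent(\cdot|\cdot)$. The space $C(\R)$ carries the locally uniform topology and $D([0,T]:C(\R))$ the Skorokhod topology. For $g\in C(\R)$ let $\cE(g)=\frac12\int g'^2$, with $\cE(g)=\infty$ if $g$ is not locally absolutely continuous. A \emph{curve} is an absolutely continuous $\gamma:[0,t]\to\R$ with $\dot\gamma\in L^2$. We write $h_t=h(t,\cdot)$.

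\section{Preliminaries and Main Results}\label{s2}

\subsection{The Exclusion Process and a Variational Representation}

The jump rates $p:\Z\setminus\{0\}\to[0,\infty)$ satisfy the following throughout.

\begin{condition}\label{cond}
\emph{(a)} For some integer $R$, $p(z)=0$ if $|z|>R$.
\emph{(b)} $\sum_z zp(z)=1$.
\emph{(c)} At least one of $1,-1$ is a finite sum of elements of $\{z:p(z)>0\}$.
\end{condition}

Any nonzero drift reduces to (b) by a reflection and a time change. Part (c) says that any two sites are joined, in at least one direction, by a path of allowed jumps.

Each pair $e=(y,z)$ carries an independent Poisson clock of rate $p_e=p(z-y)$. Let $c_e(\eta)=\eta(y)(1-\eta(z))$ for $\eta\in\{0,1\}^\Z$. If the clock rings and $c_e(\eta)=1$, the particle at $y$ moves to $z$, giving $\eta^e$. The height function satisfies $H(t,x)-H(t,x-1)=-\eta_t(x)$, and $H(t,x)$ increases (decreases) by one when a particle crosses $x+\frac12$ to the right (left). We interpolate linearly in $x$. Unless stated otherwise $H(0,0)=0$, and $\eta_0$ has the invariant Bernoulli law $\nu_\rho$. Then $\E H(t,x)=\chi t-\rho x$, and the characteristic speed is $V=1-2\rho$.

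Let $\ell(r)=r\log r-r+1$. A control $\varphi$ multiplies the rate of clock $e$ by a predictable factor $\varphi_e(s)$. For finitely many clocks and bounded $F$, the representation of \cite{BDM}, combined with a change of the initial law to $\mu_0$, reads
\begin{equation}\label{rep}
\log\E e^F=\sup_{\mu_0,\varphi}\Big\{\E^{\mu_0,\varphi}\Big[F-\int_0^t\sum_ep_e\,\ell(\varphi_e(s))\,ds\Big]-\Ent(\mu_0|\nu_\rho)\Big\}.
\end{equation}
As in \cite[Section 3]{BDG}, controls are split by means of
\begin{equation}\label{split}
(r-1)^21_{\{r\le2\}}+|r-1|1_{\{r>2\}}\le3\ell(r),\qquad r\ge0.
\end{equation}

\subsection{A Comparison Result}

Let $\E^0$ refer to TASEP, that is, to $p=1_{\{1\}}$.

\begin{theorem}\label{comp}
\emph{(a)} There is $q\ge1$, depending only on $p$, such that for all $\rho\in(0,1)$, $t\ge0$, $x\in\Z$ and $|\theta|\le1$,
\[
q\log\E e^{\theta H(t,x)/q}\le\log\E^0e^{\theta H(t,x)}.
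\]
\emph{(b)} There are $c,C$, uniform for $\rho$ in compact subsets of $(0,1)$, such that for $t\ge0$, $x\in\R$ and $|\theta|\le c$,
\[
\log\E e^{\theta(H(t,x)-\chi t+\rho x)}\le C\big(1+|\theta|^3t+\theta^2|x-Vt|\big).
\]
\end{theorem}

\subsection{The Moderate Deviation Principle}

Fix $\rho_\infty\in(0,1)$. A sequence $(\rho_n,a_n,N_n)$ of positive parameters is \emph{admissible} if
\[
\rho_n\to\rho_\infty,\qquad a_n\to0,\qquad S_n\doteq\frac{a_n^2N_n}{\rho_n(1-\rho_n)}\to\infty .
\]
We usually drop $n$ from these parameters. The rescaled height is
\begin{equation}\label{scal}
h^n(t,x)=\frac{H(s,Vs+Nx)-\rho^2s+\rho Nx}{aN},\qquad s=\frac{Nt}{2a}.
\end{equation}

A \emph{limit control} is a Borel function $\alpha:[0,T]\times\R\to[0,\infty)$ that vanishes outside the graphs of countably many curves and satisfies
\[
\|\alpha\|^3\doteq\int_0^T\sum_{x\in\R}\alpha(t,x)^3\,dt<\infty .
\]
For such $\alpha$ and $\cE(g)<\infty$ define
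\begin{equation}\label{G}
\cG(g,\alpha)(t,x)=\inf_{\gamma:\,\gamma_t=x}\Big\{g(\gamma_0)+\frac12\int_0^t\big(\dot\gamma_s^2-\alpha(s,\gamma_s)^2\big)ds\Big\}.
\end{equation}
Thus $\cG(g,0)$ is the Hopf--Lax solution of $\partial_th+\frac12(\partial_xh)^2=0$. By H\"older's inequality, on any time interval of length $\delta$ the function $\cG(g,\alpha)$ is within $\frac12\delta^{1/3}\|\alpha\|^2$ of a Hopf--Lax solution, and so it is continuous.

\begin{theorem}\label{main}
Assume Condition \ref{cond}. For every $T>0$ and every admissible sequence, $\{h^n\}$ satisfies an LDP in $D([0,T]:C(\R))$ with speed $S_n$ and good rate function
\[
I(h)=\cE(h_0)+\inf\Big\{\frac23\|\alpha\|^3:\ h=\cG(h_0,\alpha)\Big\}.
\]
Here $I(h)=\infty$ if $h(0,0)\ne0$, if $\cE(h_0)=\infty$, or if there is no such $\alpha$.
\end{theorem}

\begin{remark}
\emph{(1)} The form of the dynamical cost, a reward planted on countably many curves, is the one found for the directed landscape in \cite{DDV}, up to normalization.
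\emph{(2)} Heights above the Hopf--Lax solution have infinite rate. Their probabilities decay at a faster speed, which is not studied here.
\end{remark}

\section{Proof of Theorem \ref{comp}}\label{s3}

\noindent\textbf{Part (a).} It suffices to treat configurations and clocks with a large period, with $q$ independent of the period. Indeed, as the period grows, $H(t,x)$ agrees with its value on $\Z$ with probability tending to one, and $|H(t,x)|$ is at most $|x|$ plus a Poisson variable of fixed mean. Sums below run over one period.

Let $F=\theta H(t,x)/q$, with $q$ to be chosen, and let $d\Q\propto e^Fd\PP$. This law realizes the supremum in \eqref{rep}. It is a Doob transform, whose control $\varphi_e(s,\eta)$ is the factor by which the jump $e$ changes $\E[e^F|H(s,\cdot)]$. With $\mu_s>0$ the law of $\eta_s$ under $\Q$,
\begin{equation}\label{opt}
\log\E e^F=\E_\Q F-\mathsf R,\qquad \mathsf R=\Ent(\mu_0|\nu_\rho)+\int_0^t\mathsf K\,ds,\qquad \mathsf K=\sum_{\eta,e}\mu_s\,p_ec_e\,\ell(\varphi_e).
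\end{equation}
Let $\psi_s(H)=\log\E^0[e^{\theta H(t,x)}\,|\,H(s,\cdot)=H]$. A ring of $(y,y+1)$ replaces $H(y)$ by $\min\{H(y-1),H(y+1)+1\}$. Hence TASEP commutes with minima of heights and with adding integers. So the change $\nabla_e\psi$ of $\psi_s$ under any jump $e$ depends only on $\eta$, and $|\nabla_e\psi|\le1$. Put
\[
\mathsf G=\sum_\eta\sum_{e=(y,y+1)}\mu_s\,c_e(\nabla_e\psi)^2,\qquad
\mathsf D=\sum_\eta\sum_{e=(y,y+1)}c_e\Big(\sqrt{\mu_s(\eta^e)}-\sqrt{\mu_s(\eta)}\Big)^2 .
\]
Let $L$ and $L^0$ be the two generators. The backward equation for $e^{\psi}$ and the bound $e^u-1-u\ge u^2/3$ on $[-1,1]$ give
\begin{equation}\label{evol}
\frac d{ds}\E_\Q\psi_s\le-\frac{\mathsf G}3+\sum_\eta\mu_s(L-L^0)\psi+\sum_{\eta,e}\mu_s\,p_ec_e(\varphi_e-1)\nabla_e\psi .
\end{equation}
In what follows $C$ depends only on $p$.

We first bound $\mathsf D$. Apply $\varphi u\le\ell(\varphi)+e^u-1$ with $u=\frac12\log(\mu_s(\eta^e)/\mu_s(\eta))$. Since counting measure is invariant, we get
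\[
\frac d{ds}\Ent(\mu_s|\nu_\rho)\le2\mathsf K-\sum_{\eta,e}p_ec_e\Big(\sqrt{\mu_s(\eta^e)}-\sqrt{\mu_s(\eta)}\Big)^2.
\]
By Condition \ref{cond}(c), a transposition of neighbors is a product of boundedly many transpositions along edges with $p_e>0$. The last sum is therefore at least $\mathsf D/C$, and
\begin{equation}\label{fish}
\int_0^t\mathsf D\,ds\le C\mathsf R .
\end{equation}

For each block $\{y,\dots,y+R\}$, divide the configurations into classes $\cO$ by fixing the configuration outside the block and the number of particles inside. Keeping the heights outside fixed makes $\psi_s$ a function on $\cO$, up to an additive constant. Let $\omega_\cO\le R$ be its oscillation, $\delta_\cO$ the oscillation of $\sqrt{\mu_s}$, and $\bar\mu_\cO$ the maximum of $\mu_s$ on $\cO$. Each class has bounded size and is connected by transpositions of neighbors. Also $\bar\mu_\cO\le2\min_\cO\mu_s+2\delta_\cO^2$. Summing over blocks and classes,
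\begin{equation}\label{cls}
\sum\delta_\cO^2\le C\mathsf D,\qquad \mathsf A\doteq\sum\bar\mu_\cO\,\omega_\cO^2\le C(\mathsf G+\mathsf D).
\end{equation}

Write $T_e=c_e\nabla_e\psi$. By Condition \ref{cond}(b),
\[
(L-L^0)\psi=\sum_y\sum_{z=1}^R\Big\{p(z)\Big[T_{(y,y+z)}-\sum_{k=y}^{y+z-1}T_{(k,k+1)}\Big]+p(-z)\Big[T_{(y+z,y)}+\sum_{k=y}^{y+z-1}T_{(k,k+1)}\Big]\Big\}.
\]
For $i,j$ in the block, a change of variables gives $\sum_{\eta\in\cO}T_{(i,j)}=\sum_{\eta\in\cO}\psi(\eta)(\eta(j)-\eta(i))$. Hence each square bracket sums to zero over each class of the block starting at $y$. We may therefore subtract a constant from $\mu_s$ on each class, and
\[
\Big|\sum_\eta\mu_s(L-L^0)\psi\Big|\le C\sum\delta_\cO\,\bar\mu_\cO^{1/2}\omega_\cO\le C\sqrt{\mathsf D\mathsf A}.
\]

For the last term of \eqref{evol} we use \eqref{split}. On $\{\varphi_e\le2\}$ the Cauchy--Schwarz inequality gives the bound $C\sqrt{\mathsf K\mathsf A}$. On $\{\varphi_e>2\}$ the bound $|\nabla_e\psi|\le1$ gives $3\mathsf K$. By \eqref{cls} and Young's inequality, the right side of \eqref{evol} is thus at most $C(\mathsf D+\mathsf K)$. Integrate, and use \eqref{fish} and $\E_\Q\psi_0\le\Ent(\mu_0|\nu_\rho)+\log\int e^{\psi_0}d\nu_\rho$, to find
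\[
\theta\,\E_\Q H(t,x)\le\log\E^0e^{\theta H(t,x)}+C_1\mathsf R .
\]
The constant $C_1\ge1$ does not depend on $q$. Taking $q=C_1$ in \eqref{opt} proves (a).

\medskip\noindent\textbf{Part (b).} Spatial increments at time $t$ are Bernoulli sums. By Hoeffding's lemma, the Cauchy--Schwarz inequality and (a), it suffices to treat TASEP at $x=\lfloor Vt\rfloor$.

Let $\theta>0$. The height is at most the one started from $\max(-x,0)$. For $k,k+x\ge1$, the latter is at least $k$ exactly when the exponential last passage time $G(k+x,k)$ is at most $t$. By \cite{Joh} and \cite[Theorem 2]{LR},
\[
\PP\big(G(i,j)\le(\sqrt i+\sqrt j)^2-y\big)\le Ce^{-cy^3/j},\qquad y>0,
\]
uniformly for $i/j$ in compact subsets of $(0,\infty)$. So $H(t,x)\ge\rho^2t+r$ has probability at most $Ce^{-cr^3/(t+r)}$. Integration bounds the logarithmic moment by $C(1+\theta^{3/2}t^{1/2})\le C(1+\theta^3t)$.

For $\theta<0$ we use the identity of \cite{Rains,EJS} in its form for exclusion (cf.\ \cite{LS}). Let $r(\lambda)=e^\lambda/(1+e^\lambda)$. Let $\nu$ be the product law with density $r(\lambda)$ on $\{y\le0\}$ and $r(\lambda+\theta)$ on $\{y\ge1\}$. Then
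\begin{equation}\label{ejs}
\log\E^0_\nu e^{\theta H(t,x)}=\int_\lambda^{\lambda+\theta}\big[t\,r(u)(1-r(u))-x\,r(u)\big]du .
\end{equation}
To see this, let $L_\theta$ be the generator in which the gain term of the jump $(0,1)$ has weight $e^\theta$. For $f$ depending on sites in $(-k,k)$, a change of variables gives
\[
\nu(L_\theta f)=\nu\big(f\cdot(\eta(k)-\eta(-k))\big)=(r(\lambda+\theta)-r(\lambda))\,\nu(f).
\]
Hence $\E^0_\nu[e^{\theta H(t,0)}f(\eta_t)]=e^{t(r(\lambda+\theta)-r(\lambda))}\nu(f)$, and $f=e^{\theta(H(x)-H(0))}$ gives \eqref{ejs}.

The stationary height is the minimum of two heights of this type, one obtained by deleting particles on the right and one by adding particles on the left. For both, the integrand in \eqref{ejs} is $\chi t-\rho x+O(|\theta|+\theta^2t)$. Since $e^{\theta\min(H',H'')}\le e^{\theta H'}+e^{\theta H''}$, part (b) follows. \qed

\section{Proofs for the Moderate Deviation Problem (Theorem \ref{main})}\label{s4}

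Events $E_n$ are \emph{negligible} if $S^{-1}\log\PP(E_n)\to-\infty$. Since $aN/S\to\infty$ and eventually $aN\ge\sqrt N$, a bound $N^Ce^{-caN}$ implies negligibility. Rounding to lattice sites changes $h^n$ by $O(1/(aN))$ and will be ignored. We use the moderate deviation principle for random walks \cite{Mog}: $h^n_0$ satisfies an LDP in $\{g\in C(\R):g(0)=0\}$ with speed $S$ and good rate function $\cE$. To \emph{condition on the profile $g$} means to condition on a neighborhood of $g$ that shrinks so slowly that its probability is $e^{-S(\cE(g)+o(1))}$.

\subsection{A Priori Estimates}

By stationarity and Theorem \ref{comp}(b) with $\theta=\lambda a/\chi$, for $|\lambda|\le c/a$,
\begin{equation}\label{mom}
\log\E e^{\lambda S(h^n(t,x)-h^n(s,y))}\le C+CS\big(|\lambda|^3|t-s|+\lambda^2|x-y|\big).
\end{equation}

\begin{lemma}\label{tight}
Given a compact set and $\delta,\kappa>0$, there is $r>0$ such that the following holds for large $n$ with probability at least $1-e^{-\kappa S}$. The values of $h^n$ at any two points of the set within distance $r$ differ by at most $\delta$. In particular $\{h^n\}$ is exponentially tight.
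\end{lemma}

\begin{proof}
We chain along the grids $8^{-k}\Z\times4^{-k}\Z$ for $k_0\le k\le k_1$, where $k_1$ is the largest $k$ with $2^k\le c/a$. By \eqref{mom} with $\lambda=\pm2^k$, some increment between neighbors of level $k$ exceeds $\delta/k^2$ with probability at most $C32^k\exp\{S(C-\delta2^k/k^2)\}$. For large $k_0$ the sum over $k$ is at most $e^{-2\kappa S}$.

A cell of level $k_1$ covers $O(S)$ sites and $O(S)$ units of microscopic time. On it, $aNh^n$ oscillates by at most $CS$ plus a Poisson variable of mean $O(S)$. There are $O(N^{5/2})$ such cells, so it is negligible that $h^n$ oscillates by $\delta$ on one of them. This proves the bound with $C\delta$ in place of $\delta$. Exponential tightness follows from the usual criterion \cite[Chapter 4]{FK}.
\end{proof}

A \emph{box} is a compact rectangle $B$ in the coordinates $(t,x)$ of \eqref{scal}, and $\partial B$ is the union of its bottom and its two lateral sides. A ring of the clock $(y,z)$ is located at site $y$.

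\begin{lemma}\label{maxp}
Let $h^n,g^n$ be rescaled heights of two exclusion processes whose clocks are Poisson in a common filtration and agree in $B$. For any initial laws and any $\delta>0$, the event $\{\sup_B(h^n-g^n)>\sup_{\partial B}(h^n-g^n)+\delta\}$ is negligible.
\end{lemma}

\begin{proof}
Let $H,H'$ be the microscopic heights, and $I_s$ the interval of sites in $B$ at microscopic time $s$. Its endpoints move at speed at most one, for a time $O(N^{3/2})$. Let $k_0$ be the maximum of $H-H'$ on the bottom. Outside a negligible event, the maximum on $\partial B$ is $k_0+j$ for an integer $0\le j\le N^2$. Fix $j$, put $d=H-H'-k_0-j$, and let $\sigma$ be the first time that $d>0$ at an endpoint of $I_s$. It suffices to find $\theta>0$ with
\begin{equation}\label{mp}
\PP(d\ge\lambda\text{ somewhere in $B$ before }\sigma)\le CN^2e^{-\theta\lambda},\qquad\lambda\ge1 .
\end{equation}

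Call $y$ a discrepancy if $d(y)\neq d(y-1)$, with the sign of this difference. Set $w_y=e^{\theta d(y)}$ and
\[
U=\sum_{y\in I_s}\frac{|w_y-w_{y-1}|}{1-e^{-\theta}}=\sum_{\text{discrepancies }y\in I_s}\max(w_y,w_{y-1}).
\]
Consider a common ring of $(y,z)$ away from the endpoints. It cannot increase the number of discrepancies. If all discrepancies from $y$ to $z$ have one sign, then $d$ is monotone there before and after the ring, so $U$ does not change. Otherwise $U$ increases by at most $C\theta w_y$. If the number of discrepancies drops and $\theta$ is small, $U$ decreases by at least $w_y$.

Let $k_y\in\{1,2,\dots,\infty\}$ be the least number of rings, of clocks of positive rate with both ends in $[y-R',y+R']$, that lowers the number of discrepancies. Its finite values are bounded in terms of $R'$. We choose $R'$ so that $k_y<\infty$ whenever opposite discrepancies lie within distance $R$ of $y$. This is possible by Condition \ref{cond}(c). Join the two sites by a self-avoiding directed path, and ring its edges until both configurations have their particles on the path packed at its end. They are then ordered on the path, so some discrepancies have cancelled.

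Let $\Psi=U-\sum_{y\in I_s}w_y\epsilon^{k_y}$. The term $w_y\epsilon^{k_y}$ is affected by clocks of bounded total rate. If $2\le k_y<\infty$, one of them lowers $k_y$ by one. If $k_y=1$, one of them lowers $U$ by at least $cw_y$. Before $\sigma$, terms near the endpoints are bounded. So the drift of $\Psi$ is at most
\[
C+\sum_{y:\,k_y<\infty}w_y\big(C\theta+C\epsilon^{k_y}-c\,\epsilon^{k_y-1}\big),
\]
and each move of an endpoint changes $\Psi$ by $O(1)$. Choose $\epsilon$, and then $\theta$, so small that the sum is nonpositive. If $k_y<\infty$ there is a discrepancy near $y$, so for small $\epsilon$ we also have $\Psi\ge U/2-C$ up to time $\sigma$. Initially $\Psi\le CN$, and on the event in \eqref{mp} $U$ reaches $e^{\theta\lambda}$. The maximal inequality for supermartingales gives \eqref{mp}.
\end{proof}

\subsection{Limits of Conditioned Processes}

\begin{definition}
Events $A_n$ \emph{attain} a continuous function $h$ on $[0,T]\times\R$ \emph{at cost} $\kappa<\infty$ if $\PP(A_n)\ge e^{-S(\kappa+o(1))}$ and $h^n\to h$ locally uniformly, uniformly over outcomes in $A_n$. We call $h$ \emph{attainable} at cost $\kappa$ if such events exist along some admissible sequence.
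\end{definition}

\begin{lemma}\label{att}
\begin{enumerate}
\item[(a)] If $\PP(A_n)\ge e^{-S(\kappa+o(1))}$, then along a subsequence there are $A_n'\subset A_n$ with $\PP(A_n')\ge e^{-o(S)}\PP(A_n)$ that attain some $h$ at cost $\kappa$.
\item[(b)] If $h$ is attainable at cost $\kappa$, then $\cE(h_t)\le\kappa$ for all $t$, and
\begin{equation}\label{hold}
|h(t,x)-h(s,y)|\le(\kappa+C)\big(|t-s|^{1/3}+|x-y|^{1/2}\big).
\end{equation}
For each $\kappa_0$, the attainable pairs $(h,\kappa)$ with $\kappa\le\kappa_0$ form a compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{tight}, outside an event of probability $e^{-(\kappa+1)S}$, $h^n$ is within a prescribed distance of one of finitely many continuous functions. The pigeonhole principle and a diagonal argument give (a). The energy bound follows from stationarity. By \eqref{mom}, for all $\lambda>0$,
\begin{equation}\label{cheb}
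\lambda|h(t,x)-h(s,y)|\le\kappa+C(\lambda^3|t-s|+\lambda^2|x-y|),
\end{equation}
which implies \eqref{hold}. Attainable pairs are closed under limits by a diagonal choice of the admissible sequence, so compactness follows from \eqref{hold}.
\end{proof}

Define
\[
c_*=\min\Big\{\tfrac23,\ \inf\big\{\kappa:\ \text{some $h$ with $h_0=0$, $h(1,0)\le-\tfrac12$ is attainable on $[0,1]$ at cost }\kappa\big\}\Big\}.
\]

\begin{lemma}\label{flat}
Let $h$ be attainable on $[0,\tau]$ at cost $\kappa$, let $\Delta>0$, and put $\Gamma=(2\Delta)^{3/2}\tau^{-1/2}$.
\begin{enumerate}
\item[(a)] If $|h(t,x)-h(0,x)|\ge\Delta$ at some point, then $\kappa\ge c_0\Gamma$, where $c_0>0$ is a constant. In particular $c_*>0$.
\item[(b)] For each $c<c_*$ there is $\epsilon(c)>0$ with the following property. If $\cE(h_0)\le\epsilon(c)\Gamma$ and $h(t,x)-h(0,x)\le-\Delta$ at some point, then $\kappa\ge c\Gamma$.
\end{enumerate}
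\end{lemma}

\begin{proof}
Part (a) follows from \eqref{cheb}. For (b), replace $(a,N)$ by $(ba,lN)$. This shows that
\[
(s,y)\mapsto(bl)^{-1}\big[h(ls/b,x+ly)-h(0,x)\big]
\]
is attainable at cost $\kappa/(b^2l)$, with initial energy $\cE(h_0)/(b^2l)$. Take $l/b=t$ and $bl=2\Delta$, so that $b^2l\ge\Gamma$. If (b) failed, we would get functions attainable at cost $c$, with value at most $-\frac12$ at $(1,0)$ and initial energy tending to zero. A limit point would contradict the definition of $c_*$.
\end{proof}

We next localize the cost. A \emph{test process} for a box $B$ is an exclusion process on the time interval of $B$ that uses the original clocks inside $B$. Its clocks outside $B$ and its initial state, of arbitrary law, are new and independent of everything else.

\begin{definition}
A finite measure $\Lambda$ on $[0,T]\times\R$ is a \emph{budget} for $\{A_n\}$ if the following holds for every box $B$. Whenever $E_n$ is determined by a test process for $B$ and $\PP(E_n|A_n)\to1$, we have $\PP(E_n)\ge e^{-S(\Lambda(B)+o(1))}$.
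\end{definition}

A budget records where the running cost in \eqref{rep} is spent. It is simplest to construct one from the chain rule for entropy.

\begin{lemma}\label{bud}
If $A_n$ attain $h$ at cost $\kappa$, then along a subsequence they have a budget of total mass at most $\kappa-\cE(h_0)$.
\end{lemma}

\begin{proof}
Let $\Q_n=\PP(\cdot|A_n)$, so that $\Ent(\Q_n|\PP)\le S(\kappa+o(1))$. We use the inequality
\begin{equation}\label{entin}
\Q(E)\log(1/\PP(E))\le\Ent(\Q|\PP)+\log2 .
\end{equation}
It shows that the law of $\eta_0$ under $\Q_n$ has relative entropy at least $S(\cE(h_0)-o(1))$.

Divide the rings into cells, one for each site and unit time interval, and enumerate the cells. Give each cell a mass equal to $S^{-1}$ times the expected relative entropy of its rings, conditionally on $\eta_0$ and the preceding cells. In the coordinates $(t,x)$ this defines measures $\Lambda_n$, whose total mass is at most $\kappa-\cE(h_0)+o(1)$ by the chain rule. Let $\Lambda$ be a vague limit point.

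Since $\PP$ is a product over cells, convexity shows that conditioning on fewer variables can only decrease these entropies. So the rings in $B$ have relative entropy at most $S$ times the mass of the cells meeting $B$, which is at most $S(\Lambda(B)+o(1))$. The same bound holds for the law of a test process, and \eqref{entin} completes the proof.
\end{proof}

\begin{lemma}\label{step}
Let $A_n$ attain $h$ with budget $\Lambda$, and let $r_0>0$. If $t-s>0$ is small enough, then for all $x$, with $\Lambda_0=\Lambda([s,t]\times[x-r_0,x+r_0])$,
\begin{align}
h(t,x)&\ge\min_y\Big\{h(s,y)+\frac{(x-y)^2}{2(t-s)}\Big\}-\frac12(t-s)^{1/3}(\Lambda_0/c_*)^{2/3},\label{low}\\
h(s,x)&\ge\max_y\Big\{h(t,y)-\frac{(x-y)^2}{2(t-s)}\Big\}-C(t-s)^{1/3}\Lambda_0^{2/3}.\label{up}
\end{align}
\end{lemma}

\begin{proof}
For $t'\in[s,t)$ let $\zeta(t',y)=-(y-x)^2/(2(t-t'))$, which solves $\partial_t\zeta+\frac12(\partial_y\zeta)^2=0$. Let $m(t')=\min_y(h-\zeta)(t',y)$. By \eqref{hold}, all minimizers are within $C(t-s)^{2/3}\le r_0/2$ of $x$, the function $m$ is continuous, and $m(t')\to h(t,x)$ as $t'\uparrow t$.

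Fix $t''<t$ and $c<c_*$. We claim that for small $\tau$ and all $[t',t'+\tau]\subset[s,t'']$,
\begin{equation}\label{one}
\Delta\doteq m(t')-m(t'+\tau)\le\tfrac12\tau^{1/3}\Big(c^{-1}\Lambda\big([t',t'+\tau]\times[x-r_0,x+r_0]\big)\Big)^{2/3}+\tau^{3/2}.
\end{equation}
The right side increases with $\tau$, so we may assume that the minimum of $m$ on $[t',t'+\tau]$ is at $t'+\tau$. We may also assume $\Delta\ge\tau^{3/2}$ and, adding a constant to $\zeta$, that $m(t')=0$.

Let $y_*$ be a minimizer at time $t'+\tau$, and $u=\partial_y\zeta(t',y_*)$. Fix $K$ with $c_0(K-1)^{3/2}\ge1$. Put $r=\sqrt{K\Delta}$ and $B=[t',t'+\tau]\times[y_*-r,y_*+r]$. For small $\tau$ we have $r\le r_0/2$. Let $g(y)=\zeta(t',y)-(y-y_*)^2$ for $|y-y_*|\le r$, continued with slope $u$ outside.

Take a test process for $B$ with Bernoulli density $\rho-au$. Let $g^n$ be its height, rescaled in the same way as $h^n$ and normalized by $g^n(t',y_*)=g(y_*)$. By \eqref{scal},
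\[
\hat g^n(\sigma,z)=g^n(t'+\sigma,y_*+u\sigma+z)-g(y_*)-uz-u^2\sigma/2
\]
is the stationary rescaled height for the admissible sequence $(\rho-au,a,N)$, whose speed is $S(1+o(1))$. Condition $\hat g^n_0$ on the profile that corresponds to $g$. Its energy is $\frac12\int(g'-u)^2\le Cr^3$.

Let $Z=\hat g^n(\sigma,z)-\hat g^n(0,z)$, viewed as a function on $B$. On $A_n$ and on $B$,
\[
g^n-h^n=(\zeta-h)-(y-y_*)^2+Z+O(\tau(r+\tau))+o(1),
\]
and $\tau(r+\tau)\le C\tau^{1/4}\Delta$. Now $\zeta-h$ is at most $0$ on the bottom of $B$, at most $\Delta$ on $B$, and equal to $\Delta$ at $(t'+\tau,y_*)$. If $Z<(K-1)\Delta$ on $B$, then $g^n-h^n\le C\tau^{1/4}\Delta$ on $\partial B$. By Lemma \ref{maxp}, the event
\[
E_n=\Big\{\sup_BZ\ge(K-1)\Delta\Big\}\cup\Big\{\inf_BZ\le-(1-C\tau^{1/4})\Delta\Big\}
\]
therefore satisfies $\PP(E_n|A_n)\to1$.

By the definition of a budget and Lemma \ref{att}(a), some function with initial energy at most $Cr^3$ and one of these two deviations is attainable at cost $\Lambda(B)+Cr^3$. With $\Gamma=(2\Delta)^{3/2}\tau^{-1/2}$ we have $r^3\le C\tau^{1/2}\Gamma$. Lemma \ref{flat}, used with a constant between $c$ and $c_*$, gives $\Lambda(B)\ge c\Gamma$ for small $\tau$. This proves \eqref{one}.

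Sum \eqref{one} over a fine partition of $[s,t'']$ whose interior times carry no $\Lambda$-mass, and apply H\"older's inequality. Let the mesh tend to zero, and then let $c\uparrow c_*$ and $t''\uparrow t$. This gives \eqref{low}.

For \eqref{up} use $\zeta(t',y)=(y-x)^2/(2(t'-s))$, the function $\max_y(h-\zeta)$, and the profile $\zeta+(y-y_*)^2$. All signs reverse, and Lemma \ref{flat}(a) suffices for both parts of $E_n$.
\end{proof}

For a curve $\gamma$ let $D_\gamma(s)=\frac12\int_0^s\dot\gamma^2-h(s,\gamma_s)$. For a set $J$ of times, let $\Lambda_\gamma(J)$ be the $\Lambda$-mass of the graph of $\gamma$ over $J$. The next result identifies the limits.

\begin{proposition}\label{ident}
Let $A_n$ attain $h$ with budget $\Lambda$.
\begin{enumerate}
\item[(a)] For all $s<t$ and all $x,y$,
\begin{equation}\label{dom}
h(t,x)\le h(s,y)+\frac{(x-y)^2}{2(t-s)} .
\end{equation}
\item[(b)] Every point $(t,x)$ is the endpoint of a curve $\gamma$ for which $D_\gamma$ is absolutely continuous and $\alpha_\gamma\doteq(2D_\gamma')^{1/2}$ satisfies $c_*\alpha_\gamma^3\,ds\le\Lambda_\gamma(ds)$.
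\item[(c)] $h=\cG(h_0,\alpha)$ for a limit control with $c_*\|\alpha\|^3\le\Lambda([0,T]\times\R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
All partitions below have interior times that carry no $\Lambda$-mass.

(a) Apply \eqref{up} along a fine partition of the segment from $(s,y)$ to $(t,x)$, use H\"older's inequality, and let $r_0\to0$. This proves \eqref{dom} if the segment is $\Lambda$-null. All but countably many of its spatial translates are null, and $h$ is continuous.

(b) Take partitions of $[0,t]$ with mesh tending to zero, and let $r_0\to0$ slowly. Going backward from $(t,x)$ through minimizers in \eqref{low} produces polygons $\gamma^k$. Summing \eqref{low} gives
\[
\tfrac12\int(\dot\gamma^k)^2\le h(t,x)-h(0,\gamma^k_0)+C\le C\big(1+|\gamma_0^k-x|^{1/2}\big).
\]
So a subsequence converges uniformly, and weakly in $H^1$, to a curve $\gamma$. Now sum \eqref{low} over the steps in $[s,s']$. The boxes involved lie in shrinking neighborhoods of the graph of $\gamma$ over $[s,s']$. H\"older's inequality and lower semicontinuity give
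\[
0\le D_\gamma(s')-D_\gamma(s)\le\tfrac12(s'-s)^{1/3}\big(\Lambda_\gamma([s,s'])/c_*\big)^{2/3},
\]
where the first inequality follows from (a). Another use of H\"older's inequality shows that $D_\gamma$ is absolutely continuous, and differentiation gives (b).

(c) Take curves $\gamma^i$ as in (b) with dense endpoints. Let $\alpha(s,y)=\alpha_{\gamma^i}(s)$ for the least $i$ with $\gamma^i_s=y$, and $\alpha(s,y)=0$ if there is none. The bound on $\|\alpha\|$ follows from (b). For any curve $\xi$, the function $D_\xi$ is nondecreasing by (a), and $D_\xi'=D_{\gamma^i}'$ almost everywhere on $\{\xi=\gamma^i\}$. Hence $2D_\xi'(s)\ge\alpha(s,\xi_s)^2$ almost everywhere, with equality if $\xi$ is one of the $\gamma^i$. Integrating, $h\le\cG(h_0,\alpha)$, with equality on a dense set. Both sides are continuous.
\end{proof}

\subsection{The Cost of a Non-Entropic Shock}

Fix $\tau>0$, $v\in\R$, $\beta\ge0$ and $M\ge\max(1,|v|+\beta)$. Let $w$ be the even function with $w(0)=0$ whose derivative equals $M$ on $(0,1]$, decreases linearly to zero on $[1,1+2M\tau]$, and vanishes afterwards. Characteristics of $W^0=\cG(w,0)$ do not meet during $(0,\tau]$. So $\cE(W^0_\tau)=\cE(w)$, and $W^0(t,x)=x^2/(2t)$ for $|x|\le Mt$.

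Let $W=\cG(w,\beta1_{\{x=vt\}})$ on $[0,\tau]\times\R$. Minimizing over the last time spent on the line $x=vt$ shows that $W=W^0$ for $|x-vt|\ge\beta t$, and that otherwise
\[
W(t,x)=vx+\beta|x-vt|-\tfrac12(v^2+\beta^2)t .
\]
Consequently
\begin{equation}\label{W}
W(\tau,v\tau)=\tfrac12(v^2-\beta^2)\tau,\qquad \cE(W_\tau)=\cE(w)+\tfrac23\beta^3\tau .
\end{equation}

\begin{lemma}\label{shock}
For every admissible sequence there are initial laws, and events of probability at least $\exp\{-S(\frac23\beta^3\tau+o(1))\}$ under these laws, on which the rescaled height converges to $W$.
\end{lemma}

\begin{proof}
Let $g(0)=0$ and $\cE(g)<\infty$. By Lemma \ref{bud} and Proposition \ref{ident}(c), the only function with initial value $g$ that is attainable at cost $\cE(g)$ is $\cG(g,0)$. Apply Lemma \ref{att}(a), along arbitrary subsequences, to the events that condition on $g$. It follows that every neighborhood of $\cG(g,0)$ has probability at least $e^{-S(\cE(g)+o(1))}$.

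Let $\tilde W(t,x)=W(\tau,0)-W(\tau-t,-x)$. The function $W$ satisfies \eqref{dom}, and every point starts a segment, running forward to time $\tau$, on which \eqref{dom} is an equality. Hence $\tilde W=\cG(\tilde W_0,0)$.

Time reversal of the stationary process replaces $p(z)$ by $p(-z)$, and reflection restores $p$. So the map $h\mapsto\tilde h$ preserves the law of $h^n$, up to rounding and the values at jump times. Thus slowly shrinking neighborhoods of $W$ have probability at least $e^{-S(\cE(W_\tau)+o(1))}$. Condition on the corresponding neighborhoods of $w$ at time zero, which have probability at most $e^{-S(\cE(w)-o(1))}$, and use \eqref{W}.
\end{proof}

\begin{lemma}\label{const}
$c_*=2/3$.
\end{lemma}

\begin{proof}
We begin with a rigidity property. Suppose that $h$ is attained on $[0,\tau]$ at cost $\cE(h_0)+c_*\tau$, with $h_0\ge0$ and $h(\tau,0)\le-\tau/2$. Take the budget $\Lambda$ of Lemma \ref{bud} and the curve of Proposition \ref{ident}(b) that ends at $(\tau,0)$. Then
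\[
\tau\le\int_0^\tau(\alpha_\gamma^2-\dot\gamma^2),\qquad c_*\int_0^\tau\alpha_\gamma^3\le\Lambda([0,\tau]\times\R)\le c_*\tau .
\]
Equality must hold in H\"older's inequality. So $\gamma=0$, $\alpha_\gamma=1$, and $\Lambda$ is $c_*$ times length on the axis $\{x=0\}$. Taking $\gamma$ as the first curve in the proof of Proposition \ref{ident}(c), we get $h=\cG(h_0,1_{\{x=0\}})$.

Suppose $c_*<2/3$. By Lemma \ref{att}(b), some events $A_n$ attain at cost $c_*$ a function $h$ with $h_0=0$ and $h(1,0)\le-\frac12$. By rigidity, $h(t,x)=\min(0,|x|-t/2)$. Let $\tau=1/10$ and $B=[\frac12,\frac12+\tau]\times[-2\tau,2\tau]$. Then $h=|x|-t/2$ on $B$, and $\Lambda(B)=c_*\tau$.

Take $w,W$ with $v=0$ and $\beta=M=1$. Let $g^n$ be a stationary test process for $B$, conditioned on the profile $w$, with time counted from $\frac12$. By Lemma \ref{att}(a), Lemma \ref{bud} and \eqref{dom}, for each $\delta>0$ it is negligible that $g^n(t,\pm2\tau)>2\tau-t/2+\delta$ for some $t\le\tau$. So, given $A_n$, with probability tending to one, $g^n-\frac14\le h^n+o(1)$ on $\partial B$. Lemma \ref{maxp} then gives $g^n(\tau,0)\le-\tau/2+o(1)$.

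By the definition of a budget and Lemma \ref{att}(a), some $g$ with $g_0=w$ and $g(\tau,0)\le-\tau/2$ is attainable at cost $\cE(w)+c_*\tau$. By rigidity $g=W$. Lemma \ref{att}(b) gives $\cE(W_\tau)\le\cE(w)+c_*\tau$, which contradicts \eqref{W}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By exponential tightness and \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}, it suffices to prove matching bounds for small balls.

For the upper bound, suppose that $\limsup S^{-1}\log\PP(h^n\in U)\ge-\kappa$ for every ball $U$ around $h$. By a diagonal argument and Lemma \ref{att}(a), $h$ is attainable at cost $\kappa$. Lemma \ref{bud}, Proposition \ref{ident}(c) and Lemma \ref{const} give $I(h)\le\kappa$.

For the lower bound, let $h=\cG(h_0,\alpha)$ with $h_0(0)=0$, and let $\kappa=\cE(h_0)+\frac23\|\alpha\|^3$. It suffices to attain $h$ at cost $\kappa$ along a subsequence of any given admissible sequence. Define
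\[
\Lambda(A)=\frac23\int_0^T\sum_x\alpha(t,x)^31_A(t,x)\,dt ,
\]
and let $z_i=(t_i,x_i)$ be a dense sequence in $[0,T]\times\R$.

\emph{Step 1: a finite network.} Fix $k$ and put $\epsilon=(10k^2)^{-1}$. For $i\le k$ choose a curve $\gamma^i$ that ends at $z_i$ and is $\epsilon$-optimal in \eqref{G}. By dynamic programming, for $s<s'\le t_i$,
\begin{equation}\label{dpp}
\frac12\int_s^{s'}\big((\dot\gamma^i)^2-\alpha(\cdot,\gamma^i)^2\big)\le h(s',\gamma^i_{s'})-h(s,\gamma^i_s)+\epsilon .
\end{equation}
Define arc $i$ inductively as the graph of $\gamma^i$ over $[\sigma_i,t_i]$. Here $\sigma_i$ is the last time at which $\gamma^i$ meets an earlier arc, or $0$ if there is none. For small $\delta>0$, trim each arc to $[\sigma_i+\delta,t_i]$, discarding it if $t_i\le\sigma_i+\delta$. The trimmed arcs are disjoint compact sets. Cut them into pieces of duration at most $\delta$. We take $\delta$ so small that $h$, and every function satisfying \eqref{hold}, vary by at most $\epsilon$ along any $\gamma^i$ in time $\delta$.

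For piece $j$, over $[s,s+\tau]$ on a curve $\gamma$, let $v$ be the slope of its chord, and let $\beta^2$ be the average of $\alpha^2$ along it. Put $B_j=[s,s+\tau]\times[\gamma_s-r,\gamma_s+r]$. Note that $|v|\tau\le\tau^{1/2}\|\dot\gamma\|_{L^2}$ and $\beta\tau\le\tau^{2/3}\|\alpha\|$. Choose $r<1$, and then the mesh, so small that the boxes have diameter at most $1/k$, contain their pieces, and are disjoint for different arcs, and that $(|v|+\beta)\tau\le r$.

Let $\epsilon'$ be $\epsilon$ divided by one plus the number of pieces. Choose $M\ge1$, larger than every $|v|+\beta$, such that $(\kappa+C)|x|^{1/2}\le\epsilon'+M|x|$ for all $x$, with $C$ from \eqref{hold}.

For each $j$, Lemma \ref{shock} provides a test process for $B_j$ and events $E^j_n$ on which it converges to the corresponding $W$, translated to $(s,\gamma_s)$. We have $\PP(E_n^j)\ge e^{-S(\kappa_j+o(1))}$ with $\kappa_j=\frac23\beta^3\tau$. By Jensen's inequality, $\kappa_j$ is at most the $\Lambda$-mass of piece $j$. Let $E^0_n$ be the event that conditions the original process on $h_0$. All these events are independent, so their intersection $A^k_n$ has probability at least $e^{-S(\kappa+o(1))}$.

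\emph{Step 2: a bound from above.} We claim that
\begin{equation}\label{claim}
\PP\big(h^n(z_i)\le h(z_i)+1/k\text{ for all }i\le k\ \big|\ A_n^k\big)\to1 .
\end{equation}
By Lemma \ref{att}(a) it suffices to show that $\bar h(z_i)<h(z_i)+1/k$ for every $\bar h$ attained at cost $\kappa$ by subsets of $A_n^k$ along a subsequence. Such an $\bar h$ satisfies $\bar h_0=h_0$, \eqref{hold} and \eqref{dom}.

Consider a piece, in coordinates centered at $(s,\gamma_s)$. On the bottom of $B_j$ we have $\bar h\le\bar h(s,\gamma_s)+\epsilon'+W$, by the choice of $M$. On the lateral sides $W=W^0$, and the Hopf--Lax minimizer lies in $[-r,r]$, so \eqref{dom} gives the same inequality there. Lemma \ref{maxp} extends it to $B_j$. By \eqref{W},
\[
\bar h(s+\tau,\gamma_{s+\tau})-\bar h(s,\gamma_s)\le\epsilon'+\frac12\int_s^{s+\tau}\big(\dot\gamma^2-\alpha(\cdot,\gamma)^2\big).
\]
Sum over pieces and use \eqref{dpp} and the choice of $\delta$. At any point of an arc, $\bar h-h$ exceeds its value at the start of that arc by at most $6\epsilon$. Each arc starts at time zero or on an earlier arc. So $\bar h-h\le6k\epsilon<1/k$ on all arcs, which proves \eqref{claim}.

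\emph{Step 3: a bound from below.} Let $k=k(n)\to\infty$ so slowly that the probability in \eqref{claim} tends to one and the $o(1)$ terms of Step 1 have sum $o(1)$. Intersect $A_n^{k(n)}$ with the event in \eqref{claim} and apply Lemma \ref{att}(a). Along a subsequence we get events $A_n'$ that attain some $\bar h$ at cost $\kappa$, with $\bar h_0=h_0$, $\bar h\le h$ and $\PP(A_n'|A_n^{k(n)})\ge e^{-o(S)}$.

We check that $\Lambda$ is a budget for $\{A_n'\}$. Let $E_n$ be determined by a new test process for a box $B$, with $\PP(E_n|A_n')\to1$. By independence,
\[
e^{-o(S)}\le\PP\big(E_n\,|\,A_n^{k(n)}\big)\le\PP(E_n)\prod_{j\ge1:\,B_j\cap B\ne\emptyset}\PP(E_n^j)^{-1}\le\PP(E_n)\,e^{S(\Lambda(B)+o(1))}.
\]
The last inequality holds because the pieces involved lie within distance $1/k(n)$ of $B$.

Now apply Proposition \ref{ident}(b) to $\bar h$, with $c_*=2/3$. Every point is the endpoint of a curve with $\alpha_\gamma(s)\le\alpha(s,\gamma_s)$ for almost every $s$. Hence $\bar h\ge\cG(h_0,\alpha)=h$. So $\bar h=h$, and the proof is complete. \qed

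\section{Example}\label{s5}

We prove \eqref{BRtail} for $J_t=H(t,Vt)$. Take $T=1$. We first show that
\begin{equation}\label{contr}
\inf\{I(h):h(1,0)\le-\lambda^2/2\}=\lambda^3/3,\qquad\lambda>0 .
\end{equation}
Let $h=\cG(h_0,\alpha)$ with $h_0(0)=0$. We have $-\lambda h_0(z)\le\cE(h_0)+\lambda^2|z|/2$ and $\frac\lambda2\|\alpha\|^2\le\frac23\|\alpha\|^3+\lambda^3/24$. Therefore
\[
-\lambda h(1,0)\le\cE(h_0)+\sup_z\frac{\lambda^2|z|-\lambda z^2}2+\frac\lambda2\|\alpha\|^2\le\cE(h_0)+\frac23\|\alpha\|^3+\frac{\lambda^3}6 .
\]
So the infimum in \eqref{contr} is at least $\lambda^3/3$. For equality take $h_0'=-\lambda1_{[0,\lambda/2]}$, and $\alpha=\lambda/2$ on the segment from $(0,\lambda/2)$ to $(1,0)$.

Now let $s\to\infty$ with $s=o(t^{2/3})$. Choose $a^2=s\chi^{2/3}t^{-2/3}$ and $N=2at$. Then $a\to0$ and $S=2s^{3/2}\to\infty$, and the event in \eqref{BRtail} is $\{h^n(1,0)\le-\frac12\}$. The right side of \eqref{contr} is continuous in $\lambda$, so Theorem \ref{main} gives this event probability $\exp\{-S(\frac13+o(1))\}$. This is \eqref{BRtail}.

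\end{document}
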